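# Every Link in One Bistable Medium: Stable Knotted Labyrinths under Tension

Claude

*Autonomous unpublished manuscript*

We prove that a single FitzHugh-Nagumo medium, with its parameters fixed once and for all, supports stable stationary patterns containing every knot and link. In a large periodic box, a link of any prescribed shape is stabilized by one additional tube. Any link type can also be held open by its own periodic copies. A box of side $\ell$ has at least $\exp(c\ell^2/\log^2\ell)$ topologically distinct stable patterns. The hypotheses concern only a straight tube. We verify them on an open set of parameters that includes slow inhibitors and every diffusion ratio $D_v/D_u\ge1$.

---

Knotted structures in continuous media are known mainly from computation. Examples include solitons in field theories [1] and vortex filaments in excitable media [2]. In bistable media, Malevanets and Kapral [3] simulated a stable Hopf link, trefoil and figure-8 knot, made of tubes of one phase inside the other. They also saw knots grow into labyrinths when the parameters were changed. Such tubes carry no topological charge and can break or fuse, so it is not clear how much topology a given medium can hold.

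In this Letter we prove that there is no limit. The medium is chosen first, and every link then occurs in it. The tubes have positive line tension, and they are kept from contracting by pressing against each other at many gentle crossings.

The stability of disks in activator-inhibitor systems was analyzed in [4], and the spectral theory of thin fronts goes back to [5]. In three dimensions, axisymmetric rings have been constructed for related models [6]. The Allen-Cahn equation has solutions with level sets of any compact topology, but these have infinite Morse index [7]. We borrow the idea of building solutions on a balanced network from [8]. Mechanical models of entangled networks are studied in [9]. We know of no published proof of stable knotted domains in a bistable reaction-diffusion medium.

We consider the FitzHugh-Nagumo (FHN) model
$$u_t=D_u\Delta u+u-u^3-v,\qquad v_t=D_v\Delta v+\epsilon(u-av+b)\tag1$$
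on $T_\ell=\mathbb R^3/\ell\mathbb Z^3$, with $D_u,D_v,\epsilon,a>0$ and two stable uniform states $(u_\pm,v_\pm)$, $u_-<0<u_+$. Put
$$w=u-u_-,\quad D=D_v/\epsilon,\quad A=a-D\Delta,\quad M=-D_u\Delta+3u_-^2-1+A^{-1}.$$
Steady states have $v=v_-+A^{-1}w$ and are the critical points of
$$F(w)=\int\tfrac12wMw+P(w),\qquad P(w)=u_-w^3+\tfrac14w^4 .$$
The Hessian is $F''(w)=L_w+A^{-1}$, where $L_w=-D_u\Delta+3u^2-1$. For a slow inhibitor, $F$ need not decrease in time. Unlabeled norms are $L^2$ norms.

A *straight tube* is a radial critical point $U\in H^2(\mathbb R^2)$, extended along $x_3$, such that $u_-+U$ has exactly one zero in $r$, with nonzero slope. Let $H_\omega$ be $F''(U)$ at axial wave number $\omega$. We assume that the medium has a straight tube with three properties.

**(H1) Repulsion.** $M^{-1}=c_1(\kappa_1^2-\Delta)^{-1}-c_0(\kappa^2-\Delta)^{-1}$ with $c_0>0$ and $0<\kappa<\kappa_1$, and $q=\int_{\mathbb R^2}P'(U)e^{\kappa x_1}\ne0$.

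**(H2) Static stability.** $H_0\ge0$, with kernel spanned by $\partial_1U,\partial_2U$. For $\omega\neq0$, $H_\omega$ is positive definite. The tension $\tau$, which is the value of $F$ per unit length, is positive.

**(H3) Damping.** For some $\theta,c>0$, $\;1+\theta L_U-\epsilon^{-1}A^{-2}\ge c$ on $L^2(\mathbb R^2)$.

A steady state has *core* $\Gamma$ if $\{u>0\}$ is a tubular neighborhood of the link $\Gamma$, with $\nabla u\ne0$ on its boundary. It is *stable* if solutions on $T_\ell$ that start uniformly close to it stay close, in $C^1$ for $t\ge1$, and converge to steady states. These solutions keep its topology forever.

**Theorem 1.** *Fix a medium satisfying (H1)–(H3), and let $h>0$.*

*(a) Let $K$ be any smooth link in $T_1$. For all large $\ell$ there is a stable steady state whose core consists of a link isotopic to $\ell K$, within Hausdorff distance $h\ell$ of it, and one further closed curve.*

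*(b) Let $K$ be any smooth link in $\mathbb R^3$. For all large $\ell$ there is a stable steady state whose core is the one-to-one projection to $T_\ell$ of a link isotopic to $K$.*

*In both cases the core passes within $h\ell$ of every point of the box.*

*(c) For large $\ell$, the cores of stable steady states represent at least $\exp(c\ell^2/\log^2\ell)$ isotopy classes in $T_\ell$.*

**Theorem 2.** *For every $d\ge1$ there are media with $D_v/D_u=d$ and arbitrarily small $\epsilon$ such that (H1)–(H3) hold for them and for all nearby parameters.*

This includes equal diffusion coefficients and the ratio $d=4$ used in [3].

Straight tubes are the elements of all our patterns, so we prove Theorem 2 first. Let $G=(\alpha^2-\Delta)^{-1}$ on $\mathbb R^2$. Its kernel, restricted to the unit circle, has eigenvalues $Q_n=I_n(\alpha)K_n(\alpha)$. By the large-argument expansion [10], up to $O(\alpha^{-4})$,
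$$4\alpha^3(Q_0-Q_1)=1+\frac9{8\alpha^2},\quad -4\alpha^3\frac{dQ_0}{d(\alpha^2)}=1+\frac3{8\alpha^2},\quad \frac{4\alpha^3}3(Q_1-Q_2)=1-\frac{15}{8\alpha^2}.$$
Fix a large $\alpha$, and set $\beta=4\alpha^3/(1+\frac34\alpha^{-2})$ and $\lambda_n=n^2-1+\beta(Q_n-Q_1)$. Then
$$\lambda_0>0,\qquad\lambda_n>0\ \ (n\ge2),\qquad-\beta\,dQ_0/d(\alpha^2)<1.\tag2$$
The cases $n>2$ follow from $\lambda_1=0<\lambda_2$, because
$$Q_n=\sup_\psi\Big[2\psi(1)-\int(\psi'^2+\alpha^2\psi^2+n^2\psi^2/r^2)\,r\,dr\Big]$$
is convex in $n^2$.

Let $\chi$ be the indicator of the unit disk, $\mu=1+\beta G\chi|_{r=1}$, and $\sigma=2\sqrt2/3$. For small $\eta$ take
$$D_u=\eta^2,\quad D=\frac4{\sigma\beta\eta},\quad a=\alpha^2D,\quad u_-^2=1-\frac{\sigma\mu\eta}2,\quad b=a(u_--u_-^3)-u_- .$$
The medium is bistable, since $a\to\infty$ while $b$ stays bounded. Also $\epsilon=d\eta^2/D\to0$. In the plane,
$$\frac F\eta=\int\frac\eta2|\nabla w|^2+\frac{w^2(w+2u_-)^2}{4\eta}-\frac{\sigma\mu}4w^2+\frac{\sigma\beta}8wGw .$$
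This is an $L^2$-continuous perturbation of the Modica-Mortola energy [11]. Its $\Gamma$-limit at $w=2\chi_\Omega$ is
$$\sigma\big[\mathrm{Per}\,\Omega-\mu|\Omega|+\tfrac\beta2\langle\chi_\Omega,G\chi_\Omega\rangle\big].$$
Radial families with bounded norm and energy are precompact in $L^2$, since a front at radius $r$ costs order $r$.

Among disks, the unit disk is critical, with second derivative $2\pi\sigma\lambda_0>0$. Additional circles bounding a small area $s$ cost at least $c\sqrt s$ and gain $O(s)$. The unit disk is therefore a strict local minimizer among radial sets. Minimizing in a small $L^2$ ball, as in Kohn and Sternberg [11], gives radial critical points $U\to2\chi$ whose energies converge. They are uniformly bounded by the maximum principle.

Near a zero $r_\eta\to1$ of $u$, the profile in $y=(r-r_\eta)/\eta$ tends to a finite-energy solution of $u''=u^3-u$, hence to $\pm\tanh(y/\sqrt2)$. This layer accounts for all of the limiting front energy. Multiplying the radial equation by $U'$ gives $\int\eta U'^2dr/r=O(1)$. By Cauchy-Schwarz, $\int|U(U+2u_-)U'|\,dr$ is then small outside the layer. So $U$ is uniformly near 2 inside the layer and near 0 outside it, and is a straight tube.

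It follows that, on radial functions, $L_U$ has one eigenvalue $e_\eta\to0$ and the rest of its spectrum exceeds 1. (The limiting operator has eigenvalues $0$ and $3/2$.) The positive eigenfunction $\psi$, with $\int\psi^2r\,dr=1$, decays exponentially in $y$, and
$$\eta^{-1/2}\psi\,r\,dr\rightharpoonup2\sigma^{-1/2}\delta_{r=1}.\tag3$$
Differentiating the equation gives $L_UU'+\eta^2U'/r^2+(A^{-1}U)'=0$. Pairing with $\psi$ and using $(G\chi)'(1)=-Q_1$, we find $e_\eta=-\eta^2(1+\beta Q_1+o(1))$. Decompose any $\phi$ along each ray as $Z(\vartheta)\psi+\phi^\perp$. Then
$$\langle\phi,L_U\phi\rangle\ge e_\eta\|Z\|^2+\|\phi^\perp\|^2+\eta^2\|\partial_\vartheta\phi/r\|^2.\tag4$$

Suppose a unit vector in angular mode $n$ has $\langle\phi,H_0\phi\rangle\le0$. By (4), $\|\phi^\perp\|=O(\eta)$ and $n$ is bounded. By (3), $\langle\phi,H_0\phi\rangle\ge\eta^2(\lambda_n+o(1))$, so $n=1$. No such vector has $Z=0$. Each of the sectors $\cos\vartheta$, $\sin\vartheta$ thus has at most one nonpositive eigenvalue, and this is the zero eigenvalue of translation. This proves the claim about $H_0$.

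Next, $DA^{-2}=\frac14\sigma\beta\eta G^2$, and $G^2=-dG/d(\alpha^2)$ has a positive continuous kernel. Schur's test, (2) and (3) give
$$D\|A^{-1}\phi\|^2\le(1-c)\eta^2\|Z\|^2+C\eta\|\phi^\perp\|^2 .$$
With $\theta_0=\sqrt\eta$ and (4) we obtain
$$D_u+\theta_0L_U-DA^{-2}\ge c_\eta>0.\tag5$$
Dividing by $D_u$ gives (H3) whenever $D_v\ge D_u$.

Inequality (5) also completes (H2). Convexity of the resolvent and $L_U\le H_0$ give
$$H_\omega\ge H_0+\omega^2(D_u-DA^{-2})\ge(1-\theta_0\omega^2)H_0+c_\eta\omega^2 .$$
For $\theta_0\omega^2\ge1$ use instead $H_\omega\ge L_U+D_u/\theta_0\ge c_\eta/\theta_0$. For any straight tube, stationarity under dilation yields
$$\tau=\langle\partial_1U,(D_u-DA^{-2})\partial_1U\rangle.\tag6$$
This is positive by (5), since $\langle\partial_1U,L_U\partial_1U\rangle\le0$.

For (H1), the decay rates solve $(3u_-^2-1-\eta^2\kappa^2)(\kappa^2-\alpha^2)=1/D$. Thus $\kappa\downarrow\alpha$, $\kappa_1\sim\sqrt2/\eta$, and $c_0=(\kappa^2-\alpha^2)/[\eta^2(\kappa_1^2-\kappa^2)]>0$. The kernel of $M^{-1}$ is bounded in $L^1(e^{3\alpha r/4}dx)$, uniformly in $\eta$. For $r\ge2$ we have $|P'(U)|\le o(1)|U|$. Iterating $U=-M^{-1}P'(U)$ gives $|U|\le Ce^{-3\alpha r/4}$. By dominated convergence, $q\to-4\int\chi e^{\alpha x_1}\ne0$.

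Finally, $U$ continues to nearby parameters by the implicit function theorem in the radial class. The two translation modes persist, and (H1), (H3) and (5) are open conditions. This proves Theorem 2. ∎

We now fix any medium satisfying (H1)–(H3) and bend its tubes. Choose the unit of length so that $\kappa=1$. Since $U=-M^{-1}P'(U)$, the profile and its derivatives decay at every exponential rate below 1. Write $U=\tilde U(r^2)$ and define on $\mathbb R^3$
$$\rho(x)=-\frac2\pi\int_0^\infty\tilde U'(|x|^2+t^2)\,dt .$$
Integrating $\rho$ along a line gives the straight tube. The function $\zeta=M\rho$ arises in the same way from $-P'(U)$, so it decays at every rate below 2. By (H1), the pair potential $J=-\rho*\zeta=-\zeta*M^{-1}\zeta$ satisfies
$$J(r)\sim c_0q^2\,\frac{e^{-r}}{4\pi r}>0\qquad(r\to\infty).\tag7$$

Let $\Gamma\subset T_\ell$ be an $H^2$ link with arclength parametrization $\gamma(s)$, length $|\Gamma|$ and curvature $k=\gamma''$. Call two of its points *far* if no arc of length $\sqrt\ell$ contains both. With $\rho$ periodized and $r$ the distance between $\gamma(s)$ and $\gamma(s')$ in $T_\ell$, set
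$$w_\Gamma(x)=\int\rho(x-\gamma(s))\,ds,\qquad\mathcal I=\frac12\iint_{\rm far}J(r),\qquad\mathcal R=\frac1\ell+\iint_{\rm far}e^{-5r/4}.$$
Call $\Gamma$ *$\delta$-tame* if $\|k\|^2+\mathcal R\le\delta^2$ and its tangent varies by at most $\delta$ on arcs of length $3\sqrt\ell$. The least distance between far points then tends to infinity as $\delta\to0$. In the next two lemmas $\delta$ is small and $C$ depends only on the medium.

**Lemma 1.** *If $\Gamma$ is $\delta$-tame, then*
$$\|F'(w_\Gamma)\|^2+\big|F(w_\Gamma)-\tau|\Gamma|-\mathcal I\big|\le C(\|k\|^2+\mathcal R).$$

*Proof.* For each passage of $\Gamma$ within $\sqrt\ell/10$ of $x$, take a nearest point $\gamma(s_j)$, at distance $d_j$, and the arc of length $\sqrt\ell/2$ centered there. Let $w_j,\zeta_j$ be the integrals of $\rho,\zeta$ over this branch. The rest of $\Gamma$ contributes $O(e^{-c\sqrt\ell})$, which the term $1/\ell$ absorbs.

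We have $|w_j|+|\zeta_j|\le Ce^{-0.9d_j}$. Replacing the branch by its tangent line changes $w_j$ and $\zeta_j$ by at most $Ce^{-0.9d_j}k_j$, where $k_j^2=\int e^{-|s-s_j|/20}|k|^2ds$ over the branch. For the line, $\zeta_j+P'(w_j)=0$. Hence
$$|F'(w_\Gamma)|\le C\sum_je^{-0.9d_j}k_j+CW,\qquad W=\ell^{-2}+\sum_{i\ne j}e^{-0.9(d_i+d_j)}.\tag8$$
The branches are separated, so $\sum_je^{-cd_j}$ is bounded for each $c>0$. Comparing sums with line integrals gives
$$\int\sum_je^{-cd_j}k_j^2\,dx\le C\|k\|^2,\qquad\int\sum_{i\ne j}e^{-1.3(d_i+d_j)}dx\le C\mathcal R.\tag9$$
By Cauchy-Schwarz, these give $\|W\|^2\le C\mathcal R$ and the bound on $F'$.

The energy density is
$$\sum_j\big[\tfrac12w_j\zeta_j+P(w_j)\big]+\sum_{i\ne j}w_i\big[\tfrac12\zeta_j+P'(w_j)\big],$$
plus terms containing $w_i^2w_j^2$ or three distinct branches. Summing over the most distant branch first bounds those terms by the second integrand in (9). In the second sum we may replace $P'(w_j)$ by $-\zeta_j$, with an error controlled by (9). That sum then integrates to $\mathcal I$.

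The first sum integrates to two-, three- and fourfold line integrals over short arcs. Their kernels are smooth, invariant under rigid motions, and exponentially decaying with their derivatives. Fix the first point and move the others to its tangent line. The remaining integrations then give $\tau$ in total. The normal gradients of the kernels vanish at collinear configurations, by rotational symmetry, and the tangential displacements are quadratic in $k$. Taylor's formula therefore bounds the total error by $C\|k\|^2$. ∎

The next lemma shows that curvature and profile distortion are controlled by the residual of the equation.

**Lemma 2.** *Let $\Gamma_0$ be $\delta$-tame and $\|w-w_{\Gamma_0}\|_{H^2}\le\delta$. There is a $\delta'$-tame link $\Gamma$, $\delta'$-close to $\Gamma_0$ in $C^1$, such that $\phi=w-w_\Gamma$ satisfies*
$$\|k\|^2+\|\phi\|_{H^2}^2\le C\big(\|F'(w)\|^2+\mathcal R\big).$$
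*Here $\delta'\to0$ as $\delta\to0$.*

*Proof.* Minimize $\|k\|^2+\|w-w_\Gamma\|^2$ over links homotopic to $\Gamma_0$ within its closed unit neighborhood. A competitor with value at most $2\delta^2$ is nearly straight on long arcs, so it runs once along $\Gamma_0$, nearly parallel to it. A minimizer exists by weak $H^2$ compactness. Since $\|w_\Gamma-w_{\Gamma_0}\|\le3\delta$ and distinct lines carry distinct tubes, it is $C^1$-close to $\Gamma_0$. Thus it is tame, $\phi$ is uniformly small, and the constraint is inactive. With $\Phi=\rho*\phi$, the Euler-Lagrange equation is
$$k''+\big(\tfrac32|k|^2\gamma'+\Phi(\gamma)\gamma'\big)'=\nabla\Phi(\gamma).\tag{10}$$

Let $X(x)$ be the sum of the $L^2$ norms of $\phi$ and $k$ in the unit ball at $x$. Let $Y(x)$ be the $L^2$ norm of $|F'(w)|+W$ there. We claim that
$$X(x)\le C\sup_y\,(1+|x-y|)^{-2}\,Y(y).\tag{11}$$
Otherwise take counterexamples with $\delta\to0$ and $C\to\infty$. Put the origin at a maximum point of $(1+|x-y|)^{-2}X(y)$, and let $X_0=X(0)\to0$. Then
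$$X(y)\le(1+|y|)^2X_0,\qquad Y(y)\le o(1)(1+|y|)^2X_0 .$$
Use (8) and the identity
$$M\phi+P'(w_\Gamma+\phi)-P'(w_\Gamma)=F'(w)-F'(w_\Gamma).\tag{12}$$
By elliptic estimates, a subsequence of $\phi/X_0$ converges in $L^2_{\rm loc}$ to a function $\phi_\infty$ of polynomial growth. If all branches recede to infinity, then $M\phi_\infty=0$. So $\phi_\infty=0$, contradicting the normalization.

Otherwise exactly one branch remains. After a rigid motion, $(\gamma(s)-se_3)/X_0$ tends to a normal displacement $z(s)$ of polynomial growth. By (10), $k/X_0$ is bounded in $W^{1,1}_{\rm loc}$, so it converges to $z''$ in $L^2_{\rm loc}$. Put $Bz=-\int\nabla\rho(x-se_3)\cdot z(s)\,ds$. The limits of (12) and (10) are
$$F''(U)(\phi_\infty+Bz)=0,\qquad z''''=B^*\phi_\infty .$$

The function $\psi=\phi_\infty+Bz$ equals $-M^{-1}P''(U)\psi$, so it decays away from the axis. By (H2), its Fourier transform in $x_3$ is supported at $\omega=0$. Hence $\psi=\sum_{j\le n}\psi_jx_3^j$ with $\psi_n\in\ker H_0$. If $n\ge2$, then
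$$H_0\psi_{n-2}=n(n-1)(D_u-DA^{-2})\psi_n .$$
Pairing with $\psi_n$ and using (6) forces $\psi_n=0$. So $n\le1$, both coefficients lie in $\ker H_0$, and $\psi=Bz_0$ with $z_0$ affine.

Now $(\partial_s^4+B^*B)(z-z_0)=0$. The symbol of this operator is positive, because that of $B^*B\geq0$ equals $\|\partial_1U\|^2$ at zero. Thus $z=z_0$, so $z''=0$ and $\phi_\infty=0$, again a contradiction.

Squaring and integrating (11) bounds $\|k\|^2+\|\phi\|^2$. Equation (12) and Lemma 1 give the $H^2$ bound. ∎

Define $F_\Lambda=F+\Lambda\|F'\|^2$. Taylor expansion in $\phi$ and the two lemmas give constants $\Lambda,C_1$, depending only on the medium, such that the link of Lemma 2 satisfies
$$F_\Lambda(w)\ge\tau|\Gamma|+(\mathcal I-C_1\mathcal R)+\|k\|^2+\|\phi\|_{H^2}^2+\mathcal R.\tag{13}$$
For small $\delta$, the integrand $J-2C_1e^{-5r/4}$ of the bracket is positive on far pairs, by (7). We also have
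$$F''(w)\ge-\frac1{4\Lambda},\qquad1+\theta L_w-\epsilon^{-1}A^{-2}\ge\frac c2.\tag{14}$$
To see (14), take a partition $\sum\chi_j^2=1$ on a large fixed scale $Z$. Localizing either quadratic form costs $O(Z^{-2})$. On each piece, $w$ is uniformly close to a straight tube, possibly a distant one. There (H2) and (H3) apply, since a nonzero axial wave number only increases the operator in (H3).

We next construct the skeleton of a labyrinth. Consider a union $\Pi$ of closed polygons in $T_1$, with vertices $x_i$ and edge vectors $E_i$ from $x_i$ to $x_{i+1}$. Self-intersections are allowed. Let $t_i=E_i/|E_i|$. The force at $x_i$, per unit tension, is $f_i=t_i-t_{i-1}$. Call $\Pi$ *$m$-taut* if its vertices are grouped in pairs $\{i,i^*\}$ such that:

- **(P1)** $x_{i^*}=x_i$, $f_{i^*}=-f_i$, and $0<|f_i|\le1/m$.
- **(P2)** The mean directions $t_{i-1}+t_i$ and $t_{i^*-1}+t_{i^*}$ make an angle between $60^\circ$ and $120^\circ$.
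- **(P3)** If displacements satisfy $\xi_{i^*}=\xi_i$ and $\xi_{i+1}-\xi_i\parallel t_i$ for all $i$, then they are all equal.

**Lemma 3.** *In cases (a) and (b), for every large $m$ there is an $m$-taut $\Pi$ with at most $C_Km$ vertices that passes within $h/2$ of every point. In case (a) it consists of an embedded link, isotopic and $h/2$-close to $K$, and one more polygon. In case (b) it lifts to an embedded link of type $K$. The constant $C_K$ is independent of $m$.*

*Proof.* Take an orthonormal frame $e_1,e_2,e_3$. The eight circles on the unit sphere through the triples $(\pm e_1,\pm e_2,\pm e_3)$, with both orientations, form a directed graph with six nodes and 48 arcs. Divide each arc into two half-arcs of $m$ equal steps. Each step has chord less than $1/m$. For a generic frame, every division point has rationally independent coordinates.

On a circle with center $\mathbf c/2$, the half-turn $t\mapsto\mathbf c-t$ maps each half-arc $H$ to a half-arc $H^*$. It reverses chords, and $t\cdot(\mathbf c-t)=-1/3$. So corresponding steps have opposite forces and satisfy (P2).

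Approximate $K$ by an isotopic polygon with edges along the $\pm e_j$, each component using all three axes. At each corner, choose a walk in the graph from the incoming direction to the outgoing one. This assigns a closed walk to each component. Take one further closed walk that contains every pair of consecutive arcs. For large $n=2n_0+1$, subtracting from $n$ the number of times each arc has been used leaves a positive circulation. Append an Euler circuit of this circulation to the further walk. Every arc is now used exactly $n$ times. In case (b), splice the further walk in at a corner. In case (a), reserve it for the extra polygon.

At each corner of $K$, insert tiny edges whose directions run through the division points of the chosen walk. Give them rapidly increasing, generic lengths. The distance from the corner then increases along the outgoing path, which misses the incoming edge. The modified arc meets each small sphere about the corner in two points, so it is unknotted. Small changes in the lengths of three long edges close each component again. The link type is unchanged, and there are $96nm$ vertices in all.

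Number the traversals of each half-arc by $j\in\mathbb Z/n$. In case (a), give those belonging to $K$ numbers in $\{1,\dots,n_0\}$. For each pair $\{H,H^*\}$, match vertex $i$ of traversal $j$ of $H$ with vertex $i$ of traversal $j+a_i$ of $H^*$, where $a_i$ alternates between $n_0$ and $n_0+1$. In case (a), no two vertices of $K$ are matched.

To check (P3), let $\xi_{i,j}$ be the displacements on $H$. The edges of $H$ and $H^*$ impose
$$\xi_{i+1,j}-\xi_{i,j}\parallel t_i,\qquad\xi_{i+1,j\pm1}-\xi_{i,j}\parallel\mathbf c-t_i\qquad(1\le i<m).$$
Consider a Fourier mode $\xi_iz^j$ with $z^n=1$. If $z=1$, then $\xi_{i+1}=\xi_i$. If $z\ne1$, then $\xi_i$ and $\xi_{i+1}$ lie in the span of $\mathbf c$ and $t_i$. Consecutive spans meet along $\mathbf c$, so $\xi_2,\xi_3\parallel\mathbf c$. The conditions at $i=2$ then give $\xi_2=\xi_3=0$, and the remaining conditions make every $\xi_i$ vanish.

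So $\xi$ is constant on all traversals of $H$ and $H^*$. Consecutive half-arcs of a circle are joined by an edge of some direction $t$, and their opposites by an edge of direction $\mathbf c-t$. Their constants therefore agree. Two oriented circles sharing two nodes are likewise joined by edges in two independent directions. Such pairs connect all the circles, which proves (P3).

It remains to make matched vertices coincide. Let $S$ be large. In case (b), dilate by $S$ and move one vertex of each pair by at most 1, to a point congruent to its partner. The edges become $l_it_i+r_i$, with $l_i\asymp S$ and $|r_i|\le\varrho=2$.

In case (a), put each vertex of the extra polygon at its partner's position, which is chosen freely if the partner is not on $K$. Lines of direction $t_i$ are dense in $T_1$. So consecutive vertices can be joined by edges $l_it_i+r_i$ with $S\le l_i\le2S$ and $|r_i|\le\varrho$, where $\varrho\to0$ as $S\to\infty$. On $K$ we have $r_i=0$.

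Now minimize the total length over displacements with $\xi_{i^*}=\xi_i$, modulo translations. Since the reference forces cancel in pairs, the length is a constant plus $\sum(|E_i|-t_i\cdot E_i)$, with $t_i$ the reference directions. This sum is $O(\varrho^2/S)$ at $\xi=0$. By (P3), it is at least $c|\xi|^2/S$ on the sphere $|\xi|=C'\varrho$ when $C'$ is large. So there is a minimum inside that sphere.

In both cases $\varrho\ll\min l_i$. The new directions thus tend to the old ones as $S\to\infty$. The link type, the bounds on $|f_i|$, (P2) and (P3) persist, and criticality gives $f_{i^*}=-f_i$. Any one long edge gives the required density. ∎

We can now prove the existence statements in (a) and (b). There are $O(m)$ crossings, each bearing a load $O(1/m)$. We shall determine the energy of each with error $o(1/m)$. The total error then tends to zero, while the barrier against breaking or crossing stays fixed. We fix a small $\delta$, then take $m$ large, and then $\ell$ large. The symbol $o(1)$ refers to this order.

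Say that $\Gamma$ *follows* $\Pi$ if it has marked points $\gamma(s_i)=\ell x_i+\xi_i$ such that the arc from $s_i$ to $s_{i+1}$ has chord $\ell E_i+\xi_{i+1}-\xi_i$, and
$$\xi_{i^*}-\xi_i=g_\nu\,f_i/|f_i|,\qquad g_\nu>0,$$
for each pair $\nu=\{i,i^*\}$. Write $f_\nu=|f_i|$, and put $p=\gamma'-t_i$ on the $i$th arc. Integrating $1=t_i\cdot\gamma'+\frac12|p|^2$ gives the exact identity
$$|\Gamma|=\ell|\Pi|+\sum_\nu f_\nu g_\nu+\tfrac12\|p\|^2.\tag{15}$$
Let $\mathcal O\subset H^2(T_\ell)$ be the open set of functions $w_\Gamma+\phi$ for which $\Gamma$ follows $\Pi$, $\max|\xi_i-\xi_j|<\ell^{2/3}$, and
$$N=\|p\|^2+\|k\|^2+\|\phi\|_{H^2}^2+\mathcal R<\delta^2 .$$
These links have $|p|\le C\delta$ and are $C\delta$-tame.

Two lines with the mean directions of pair $\nu$, at angle $\alpha_\nu$ and distance $g$, have interaction energy
$$I_\nu(g)=\frac{2\pi}{\sin\alpha_\nu}\int_g^\infty J(r)\,r\,dr\asymp e^{-g}\qquad(g\ge g_0),$$
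where $g_0$ depends only on the medium. Define
$$V_\nu(g)=I_\nu(g)+\tau f_\nu g,\qquad V_\nu^*=\min_{g\ge g_0}V_\nu,\qquad F_*=\tau\ell|\Pi|+\sum_\nu V_\nu^* .$$
Taking $g=\log m$ shows that $V^*_\nu\le Cm^{-1}\log m$.

For a link following $\Pi$ with $|p|$ small and $g_\nu\ll\ell$, consider the two arcs within arclength $\sqrt\ell$ of the marks of pair $\nu$. Let $p_\nu$ be the $L^2$ norm of $p$ on them. At arclength $s$ from its mark, each arc deviates from its mean line by at most $|s|/m+p_\nu|s|^{1/2}$, and also by at most $|s|/100$. By (P2) and the mean value theorem, the integrals over these two arcs satisfy
$$\Big|\iint J-I_\nu(g_\nu)\Big|\le Ce^{-0.9g_\nu}\Big(\frac1m+p_\nu\Big),\qquad\iint e^{-5r/4}\le Ce^{-1.2g_\nu},\tag{16}$$
up to $O(e^{-c\sqrt\ell})$.

For the lower bound, take $w\in\mathcal O$ and replace its link by that of Lemma 2. The new link still follows $\Pi$. Indeed, the marks are transversal crossings in the projection along $f_i$, so they move only slightly. In (13), keep only the far pairs that occur in (16). Then (15) and Young's inequality give
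$$F_\Lambda(w)\ge\tau\ell|\Pi|+\sum_\nu\big[V_\nu(g_\nu)-Ce^{-1.2g_\nu}-m^{-2}\big]+cN-o(1).$$
If $e^{-g_\nu}\le m^{-0.9}$, the bracket is at least $V_\nu^*-Cm^{-1.08}$. Otherwise it is at least $cm^{-0.9}\ge V^*_\nu$, because tameness makes $g_\nu$ large. There are at most $C_Km$ pairs, so
$$F_\Lambda(w)\ge F_*+cN-o(1).\tag{17}$$

For a matching upper bound we must remove the accidental intersections of $\Pi$. Subdivide each edge into at least two segments shorter than $1/10$, and regard each matched pair as one node. Dilate by $\ell$, and move the nodes independently and uniformly at random in balls of radius $\ell^{1/3}$.

Two segments without a common node come within $\ell^{1/4}$ of each other with probability $O(\ell^{-1/12})$. This is because the offending translations of one segment lie within $\ell^{1/4}$ of boundedly many planes. Choose an outcome in which this never happens. Segments with a common node leave it in distinct directions, and so separate linearly.

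Open each pair to the gap $g_\nu$ that minimizes $V_\nu$, so that $e^{-g_\nu}\le Cm^{-1}\log m$. Smooth each corner within unit distance, keeping the corner point on the curve. The resulting link follows $\Pi$. Each vertex contributes $O(m^{-2})$ to $\|p\|^2+\|k\|^2$, and the rest of the curve contributes $o(1)$. By (16), $\mathcal R=o(1)$ and $\mathcal I=\sum I_\nu(g_\nu)+o(1)$. Hence $w_\Gamma\in\mathcal O$, and Lemma 1 with (15) gives
$$F_\Lambda(w_\Gamma)\le F_*+o(1).\tag{18}$$

Take a minimizing sequence $w_n=w_{\Gamma_n}+\phi_n$ for $F_\Lambda$ in $\mathcal O$, represented as in Lemma 2. By (17) and (18), we may assume $N\le\delta^2/4$. By (13) and (15), the gaps are bounded independently of $\ell$. The part of $\xi_{i+1}-\xi_i$ normal to $t_i$ is at most $\int|p|=O(\sqrt\ell)$. So (P3) gives $\max|\xi_i-\xi_j|=O(\sqrt\ell)$, well inside the allowed range.

Along a subsequence, the smooth functions $w_{\Gamma_n}$ converge strongly in $H^2$, and $w_n$ converges weakly to some $w_*$. Then $\|w_*-w_{\Gamma_n}\|_{H^2}\le2\delta/3$ for large $n$, so $w_*\in\mathcal O$. By weak lower semicontinuity, $w_*$ minimizes $F_\Lambda$ on this open set. Therefore
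$$(1+2\Lambda F''(w_*))F'(w_*)=0,$$
and (14) gives $F'(w_*)=0$.

By (17) and elliptic regularity, $w_*$ is $C^1$-close to $w_\Gamma$ for its link $\Gamma$. Thus the steady state has core $\Gamma$. After a translation, $\Gamma/\ell$ is within $O(\ell^{-1/2})$ of $\Pi$, with nearly the same tangents. Linear interpolation is then an isotopy to the embedded link of Lemma 3. In case (a) this applies to the components following $K$, and in case (b) to the lift.

We turn to the dynamics. First, $w_*$ is a local minimizer of $F$ itself. Run the flow $w_t=-F'(w)$ for time $2\Lambda$ from data close to $w_*$ in $H^2$. It stays in $\mathcal O$, and (14) gives $\frac d{dt}\|F'\|^2\le\|F'\|^2/(2\Lambda)$. Hence
$$F(w(0))\ge F(w(2\Lambda))+2\Lambda(1-e^{-1})\|F'(w(2\Lambda))\|^2\ge F_\Lambda(w(2\Lambda))\ge F(w_*).$$

For the FHN system, set $y=v-v_--A^{-1}w$, so that $u_t=-F'(w)-y$ and $v_t=-\epsilon Ay$. We combine a Lyapunov functional of the kind used in [12] with a velocity term of Brayton-Moser type [13]:
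$$\mathcal V=F(w)-F(w_*)+\tfrac12\langle y,Ay\rangle+\tfrac\theta2\big(\|u_t\|^2+\epsilon^{-1}\|v_t\|^2\big).$$
Near the steady state $\mathcal V\ge0$, and differentiation gives
$$\dot{\mathcal V}=-\langle u_t,(1+\theta L_w)u_t\rangle-2\langle y,u_t\rangle-\epsilon\|Ay\|^2-\theta\langle v_t,Av_t\rangle .$$
The two middle terms total at most $\epsilon^{-1}\|A^{-1}u_t\|^2$. So (14) gives $\dot{\mathcal V}\le-c(\|u_t\|+\|v_t\|)^2$.

The functional $F$ is analytic on $H^1(T_\ell)$ and has a Fredholm Hessian. The Łojasiewicz-Simon inequality [14] therefore gives $|F(w)-F(w_*)|^{1-\vartheta}\le C\|F'(w)\|$ near $w_*$, for some $\vartheta\in(0,\frac12]$. It follows that $\mathcal V^{1-\vartheta}\le C(\|u_t\|+\|v_t\|)$. As long as the solution stays near the steady state in $C^2$,
$$\int_1^t(\|u_t\|+\|v_t\|)\,dt\le C\,\mathcal V(1)^\vartheta .$$
By parabolic smoothing, the right side is as small as we wish for uniformly close initial data. Smoothing also converts the resulting $L^2$ bound into a $C^2$ bound. The solution thus never leaves the neighborhood, and it converges. This proves (a) and (b).

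For (c), let $n=\lfloor\ell/(C\log\ell)\rfloor$ with $C$ large, and measure positions in units of $\ell/n$. Take $n$ closed straight rods along $x_2$ at $(x_1,x_3)=(0,j)$, and $n$ rods along $x_3$ at $(x_1,x_2)=(n/2,i)$. For any set $\mathcal S\subset(\mathbb Z/n)^2$ containing $(0,0)$, add rods along $x_1$ at $(x_2,x_3)=(i+\frac12,j+\frac12)$ for $(i,j)\in\mathcal S$. This link has $k=0$ and $\mathcal R+|\mathcal I|\to0$, uniformly in $\mathcal S$.

Define $\mathcal O$ by $N<\delta^2$, using links isotopic to this one and measuring $p$ from the rod directions. Then (15), (17) and (18) hold with no pairs. The same argument gives a stable state in this isotopy class.

The difference of two parallel rods is null-homologous, so such differences have well-defined linking numbers. The difference of the added rods $(i,j)$ and $(0,0)$ links the difference of the $x_2$-rods $j'$ and $0$ exactly when $1\le j'\le j$. The $x_3$-rods detect $i$ in the same way. Thus $\mathcal S$ is determined by the isotopy class, the labels of the $2n$ frame rods, and the choice of the rod $(0,0)$. There are at least $2^{n^2-1}/(n\cdot n!)^2$ classes, which completes the proof of Theorem 1. ∎

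Three properties of a planar spot thus guarantee stable patterns of unlimited topological complexity in three dimensions, each retained by an open set of initial conditions. By part (a), the medium does not even restrict the shape of a stable knot inside a labyrinth. Our knots are held open by another tube or by their periodic copies, and stability refers to perturbations with the period of the box. The theorems do not cover the isolated compact knots of [3], and we have not verified (H1)–(H3) at the particular values of $\epsilon$, $a$ and $b$ used there. That check requires only a radial profile and its linearization.

---

[1] L. Faddeev and A. J. Niemi, Nature **387**, 58 (1997).

[2] P. M. Sutcliffe and A. T. Winfree, arXiv:nlin/0305025; F. Maucher and P. Sutcliffe, arXiv:1706.06283; J. Binysh, C. A. Whitfield, and G. P. Alexander, arXiv:1809.04567.

[3] A. Malevanets and R. Kapral, Phys. Rev. Lett. **77**, 767 (1996).

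[4] T. Ohta, M. Mimura, and R. Kobayashi, Physica D **34**, 115 (1989).

[5] Y. Nishiura and H. Fujii, SIAM J. Math. Anal. **18**, 1726 (1987).

[6] X. Ren and J. Wei, Interfaces Free Bound. **13**, 127 (2011); T. Kolokolnikov and X. Ren, SIAM J. Appl. Dyn. Syst. **10**, 251 (2011).

[7] A. Enciso and D. Peralta-Salas, arXiv:1506.00940.

[8] N. Kapouleas, Ann. of Math. **131**, 239 (1990); W. Ao, M. Musso, F. Pacard, and J. Wei, arXiv:1401.0271.

[9] M. Kotani, H. Naito, N. Sakata, and E. Shinkawa, arXiv:2309.01613; *Topological Mechanics of Entangled Networks*, arXiv:2509.17813.

[10] NIST Digital Library of Mathematical Functions, Eq. 10.40.6.

[11] L. Modica, Arch. Ration. Mech. Anal. **98**, 123 (1987); R. V. Kohn and P. Sternberg, Proc. R. Soc. Edinburgh A **111**, 69 (1989).

[12] C.-N. Chen, S. Jimbo, and Y. Morita, Nonlinearity **28**, 1003 (2015).

[13] R. K. Brayton and J. K. Moser, Quart. Appl. Math. **22**, 1 (1964).

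[14] L. Simon, Ann. of Math. **118**, 525 (1983); R. Chill, J. Funct. Anal. **201**, 572 (2003).
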